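\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\B}{{\sf B}}
\newcommand{\dd}{{\sf d}}
\newcommand{\one}{\mathbf 1}

\title[The critical exponent for the stability of Alexandrov's theorem]{The critical exponent for the weak stability of Alexandrov's theorem in the hyperbolic and Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study domains whose mean curvature is close to a constant only in a weak sense: the first variation is small on bounded vector fields with gradient in $L^p$ of the domain. For $p<2$ we prove that the domain is close to a union of equal balls, at the optimal linear rate. In every dimension the estimate depends on the domain only through its diameter. For $p>2$ stability fails, and almost critical domains may converge to a double bubble. For $p=2$ the estimate holds up to a logarithmic correction.

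The proof associates to every domain a bounded divergence free vector field whose first variation of the area has a sign, and vanishes only on unions of balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with the stability of the following classical result \cite{Al}.

\medskip
\noindent{\bf Alexandrov's theorem.} {\em In the hyperbolic and in the Euclidean space, geodesic spheres are the only connected closed embedded hypersurfaces of constant mean curvature.}
\medskip

Ciraolo and Vezzoni \cite{CV1,CV2} proved that a hypersurface which satisfies a touching ball condition and an area bound is close to a sphere, linearly in the oscillation of its mean curvature. Without the touching ball condition one has to allow several spheres joined by small necks. We ask how weakly the mean curvature may approach a constant if this description is to remain true. It turns out that no Lebesgue norm of the difference needs to be small, and that there is a critical exponent in the scale of dual Sobolev norms.

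Let $M$ be $\mathbb H^n$ or $\mathbb R^n$, $n\ge2$. Throughout, $\Omega\subset M$ is a bounded open set, not necessarily connected, with smooth boundary $S$ and outward unit normal $N$, and $H$ is the sum of the principal curvatures of $S$. We fix $r>0$ and let $\lambda$ be the mean curvature of the boundary of a ball $\B_r$ of radius $r$. For $1\le p\le\infty$ we set
\begin{equation*}
\delta_p(\Omega)=\sup\Big\{\int_S(H-\lambda)\,K\cdot N\ :\ \|K\|_{L^\infty(\Omega)}+\|\nabla K\|_{L^p(\Omega)}\le1\Big\},
\end{equation*}
where $K$ ranges over the $C^1$ vector fields on $\overline\Omega$. This is a dual norm of the first variation of $|S|-\lambda|\Omega|$, and it becomes weaker as $p$ increases. We can now state the main theorem.

\begin{theorem}\label{main}
Let $1\le p<2$ and let $\Omega$ have diameter at most $D$. There are an integer $J\ge0$ and points $c_1,\dots,c_J\in M$ such that
\begin{equation}\label{estimate}
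\int_M\Big|\one_\Omega-\sum_{i=1}^J\one_{\B_r(c_i)}\Big|+\Big||S|-J|\partial\B_r|\Big|\le C\,\delta_p(\Omega),
\end{equation}
where $C$ depends only on $n$, $p$, $r$ and $D$.

For $p=2$, if $\Omega$ satisfies an exterior touching ball condition of radius $\rho$, then \eqref{estimate} holds with right hand side
$$
C\big(\delta_2(\Omega)+\delta_2(\Omega)^2\log^2(2+1/\rho)\big),\qquad C=C(n,r,D).
$$
\end{theorem}

For $p<2$ we assume no bound on the area, on the curvatures or on the topology of $S$, and no sign condition on $H$. By \eqref{estimate}, the balls overlap in a set of volume at most $C\delta_p(\Omega)$. The linear rate is optimal, as one sees by perturbing a sphere with a spherical harmonic of degree two.

Clearly $\delta_p(\Omega)\le\|H-\lambda\|_{L^1(S)}$, and for $p>1$ no converse holds. For example, consider the normal graphs of $j^{-2}\cos(j\omega_1)$ over $\partial \B_r$, where $\omega_1$ is a coordinate function on the sphere. The functions $H-\lambda$ are bounded and tend to zero weakly, but not in $L^1$, while $\delta_p\to0$ by compactness of the trace operator.

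The next result shows that $2$ is the critical exponent.

\begin{theorem}\label{counter}
Let $p>2$; if $M=\mathbb H^n$ assume that $\coth r>3$. There are connected smooth open sets $\Omega_j$, with uniformly bounded diameters and boundary areas, such that $\delta_p(\Omega_j)\to0$ and $\Omega_j$ converges in measure to the union of two distinct overlapping balls of radius larger than $r$.
\end{theorem}

We do not know whether the logarithm at $p=2$ can be removed. Theorem \ref{main} applies in particular to drops in which surface tension is balanced by the pressure and by a small stress in the bulk.

\begin{corollary}\label{stress}
Let $q>2$, let $\Omega$ have diameter at most $D$ and let $T$ be a $C^1$ field of endomorphisms on $\overline\Omega$. Then \eqref{estimate} holds with right hand side
$$
C(n,q,r,D)\Big(\|(H-\lambda)N-TN\|_{L^1(S)}+\|\dv T\|_{L^1(\Omega)}+\|T\|_{L^q(\Omega)}\Big).
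$$
\end{corollary}

We now compare these results with the literature. In $\mathbb R^n$, closeness to a union of balls was first quantified by Ciraolo and Maggi \cite{CM}, for uniformly small $H-\lambda$. A qualitative result for mean convex domains and $L^2$ deviations is in \cite{DMMN}; see also \cite{DM}. Power rates were obtained by Julin and Niinikoski \cite{JN} for $L^{n-1}$ deviations, and by Poggesi \cite{Po} for $L^1$-type deviations under a bound on the negative part of $H$. The optimal rate in the presence of bubbling is recorded as open in \cite{Po,GP}. Estimates under assumptions which exclude bubbling can be found in \cite{CV1,KM,MP,FZ,GP} for $\mathbb R^n$ and in \cite{CV2,CRV,Sc,SX} for $\mathbb H^n$. The quantitative results just quoted measure $H-\lambda$ by Lebesgue-type norms on $S$. Several of them control the Hausdorff distance, which is impossible in our setting because of thin tentacles and small cavities.

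We describe the idea of the proof in $\mathbb R^n$. Let $\Delta f=n$ in $\Omega$ with $f=0$ on $S$, as in Reilly's proof of Alexandrov's theorem \cite{Re}. The field $K=x-\nabla f$ is divergence free, and $\int_SH\,K\cdot N=\int_\Omega\Delta R$, where $R^2=|\nabla f|^2-2f$ is Weinberger's function \cite{We}. The function $R$ is subharmonic (see \cite[theorem 8]{Tor}), and $\Delta R$ is comparable to $|\nabla K|^2/R$. This is not enough for us, since $R$ admits no a priori bound. We therefore replace the Laplacian with a quasilinear operator whose flux saturates, and we adapt it to the curvature of $M$. Related identities are known for the $p$-Laplacian \cite{CF} and, with the weight $V$ below, for linear equations in space forms \cite{QX}.

Set $k=1$, $\sn=\sinh$ if $M=\mathbb H^n$, and $k=0$, $\sn t=t$ if $M=\mathbb R^n$. Let $\cs=\sn'$, so that $\lambda=(n-1)\cs r/\sn r$. We write $d_q$ for the distance from $q$, fix $o\in\Omega$ and put
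$$
X=\sn (d_o)\nabla d_o,\qquad V=\cs (d_o).
$$

\begin{theorem}\label{key}
Let $1\le p<2$ and let $\Omega$ have diameter at most $D$. There is a smooth vector field $Z$ on $\overline\Omega$, equal to a positive multiple of $N$ on $S$, with the following properties. If $y=\sqrt{1+k|Z|^2}$, then $K=yX-VZ$ is divergence free and
$$
|Z|\le C,\qquad \|\nabla Z-yI\|_{L^p(\Omega)}^2\le C\int_SH\,K\cdot N .
$$
The constant $C$ depends on $\Omega$ only through $D$.
\end{theorem}

No assumption on $H$ is made here. The equation $\nabla Z=yI$ characterizes the fields $\sn(d_q)\nabla d_q$, so theorem \ref{key} contains Alexandrov's theorem. Its proof assigns to each point of $\Omega$ a center and a radius. In section \ref{local} we show that the radius concentrates at $r$ and the center at finitely many points. In section \ref{proofmain} we use the center to separate the bubbles, and we linearize around each of them. Theorem \ref{counter} is proved in section \ref{proofcounter} by cutting perforated cracks into a domain.

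\section{Preliminaries}\label{prelim}
The letter $C$ denotes positive constants depending only on $n,p,r,D$. We regard $\nabla Y$ as the endomorphism $e\mapsto\nabla_eY$ and we set $(u\otimes v)e=(v\cdot e)u$. We have
$$
\Ric=-k(n-1)g,\qquad \nabla X=VI,\qquad \nabla V=kX,
$$
and $k|X|/V\le\gamma_0:=k\tanh D<1$ on $\Omega$. We will use the standard formulas
\begin{equation}\label{boch}
\dv\big(\nabla_WY-(\dv Y)W\big)=\tr(\nabla Y\,\nabla W)-\dv Y\dv W+\Ric(Y,W)
\end{equation}
and $\int_S\dv_SY=\int_SH\,Y\cdot N$. The second one, with $Y=X$, gives
\begin{equation}\label{area}
(n-1)|S|\le\int_SH\,X\cdot N\le\lambda n\int_\Omega V+C\delta_p(\Omega)\le C(1+\delta_p(\Omega)).
\end{equation}
Since $S$ is smooth, $\Omega$ satisfies an exterior touching ball condition of some radius $\rho$, and we may assume $\rho\le1$.

\subsection{A torsion problem with saturated flux}
Let $z_0=\sn(D+2r)$. Given $L\ge1$, we choose a smooth nondecreasing function $m\colon[0,\infty)\to[1,e^{L+1}]$ which equals $1$ on $[0,z_0]$, equals a constant $\ge e^L$ on $[z_0+1,\infty)$, and satisfies
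\begin{equation}\label{kappa}
1\le\kappa(z):=1+\frac{z\,m'(z)}{m(z)}\le C(1+\log m(z))^2
\end{equation}
with $C$ independent of $L$. To construct it, fix a smooth nondecreasing function $\ell$ on $[0,z_0+1)$ which vanishes on $[0,z_0]$ and equals $(z_0+1-z)^{-1}$ near $z_0+1$. Then let $\log m=\theta\circ\ell$, where $\theta$ is smooth, $0\le\theta'\le1$, $\theta(t)=t$ for $t\le L$ and $\theta$ is constant for $t\ge L+1$.

The map $Z\mapsto\xi=m(|Z|)Z$ is a diffeomorphism of each tangent space. Writing $z=|Z|$ and $y=\sqrt{1+kz^2}$, we define
$$
\mathcal A(x,\xi)=VZ-yX,\qquad \gamma=\frac{kz}{yV}\,X,\qquad \nu=\frac Zz .
$$
Note that $|\gamma|\le\gamma_0$. Where $z=0$, $\nu$ denotes an arbitrary unit vector. If $e=e_1\nu+e'$ with $e'\perp\nu$, then
\begin{equation}\label{elliptic}
e\cdot D_\xi\mathcal A\,e=\frac Vm\Big(|e'|^2+\frac{e_1^2-e_1\,\gamma\cdot e}{\kappa}\Big)\ge(1-\gamma_0)\frac Vm\Big(|e'|^2+\frac{e_1^2}\kappa\Big).
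\end{equation}
Thus, for fixed $L$, $\mathcal A$ is smooth, $D_\xi\mathcal A$ is bounded and uniformly positive, and $|\mathcal A|+|D_x\mathcal A|$ grows at most linearly in $\xi$. Under these conditions the Dirichlet problem
\begin{equation}\label{pde}
\dv\mathcal A(x,\nabla f)=0\ \text{ in }\Omega,\qquad f=0\ \text{ on }S
\end{equation}
has a solution $f\in C^\infty(\overline\Omega)$, by \cite[theorem 15.11]{GT} and Schauder theory. The comparison principle holds by \eqref{elliptic}. From now on $Z,z,y,\gamma,\nu,m,\kappa$ are evaluated at $\xi=\nabla f$. Then \eqref{pde} says that $K=yX-VZ$ is divergence free.

\begin{lemma}\label{barrier}
One can choose $L\le C\log(2+1/\rho)$ in such a way that $f<0$ in $\Omega$,
$$
Z=zN\ \text{ and }\ 0<z\le z_0+2\ \text{ on }S,\qquad\text{and}\qquad\int_\Omega m\le C.
$$
\end{lemma}

\begin{proof}
Since $\dv\mathcal A(x,0)=-nV$, we have $\dv(\bar a\nabla f)=nV>0$, where $\bar a=\int_0^1D_\xi\mathcal A(x,t\nabla f)\,dt$. The strong maximum principle and Hopf's lemma give $f<0$ in $\Omega$ and $\partial_Nf>0$ on $S$. The function $-\int_{d_o}^D\sn t\,dt$ has gradient $X$, solves the equation in $\Omega$ and is nonpositive. Hence $f\ge-C_0$, with $C_0=\int_0^D\sn t\,dt$.

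Let $\B_\rho(q)$ be an exterior ball touching $S$ at $x_0$, and let $0<\varepsilon\le\rho$. On the annulus $\rho\le d_q\le\rho+\varepsilon$ consider the radial function $f_*$ which vanishes for $d_q=\rho$ and has gradient
$$
-m(\zeta)\,\zeta\,\nabla d_q,\qquad \zeta=z_0+2-\frac{d_q-\rho}\varepsilon .
$$
Since $\Delta d_q\le C/\rho$, in the part of the annulus lying in $\Omega$ we have
$$
\dv\mathcal A(x,\nabla f_*)=-\dv\Big(V\zeta\nabla d_q+\sqrt{1+k\zeta^2}\,X\Big)\ge V\Big(\frac{1-\gamma_0}\varepsilon-\frac C\rho\Big).
$$
This is nonnegative for $\varepsilon=\rho/C$. Choose $L=\max\{1,\log(C_0/\varepsilon)\}$. Then $f_*\le-e^L\varepsilon\le-C_0$ on the outer sphere, and comparison gives $f_*\le f\le0$, with equality at $x_0$. Therefore $z(x_0)\le z_0+2$.

Finally, testing \eqref{pde} with $f$ gives $\int_\Omega m\,(Vz^2-yX\cdot Z)=0$. Where $z\le z_0$ the integrand is bounded by $C$. Where $z\ge z_0$ we have $Vz-y|X|=\sn(\sn^{-1}z-d_o)\ge\sn2r$, so the integrand is at least $m/C$. The last assertion follows.
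\end{proof}

\subsection{The center and the radius}
We set $A=\nabla Z-yI$. The Hessian of $f$ is $m(I+(\kappa-1)\nu\otimes\nu)\nabla Z$. Since it is symmetric, with respect to the splitting $\mathbb R\nu\oplus\nu^\perp$ we can write
$$
A=\begin{pmatrix}b&t^{T}\\ \kappa t&Q\end{pmatrix},\qquad Q=Q^T .
$$
We put
$$
\tau=A^T\nu=b\nu+t,\qquad G=b^2+\kappa|t|^2+|Q|^2,
$$
so that
\begin{equation}\label{AG}
|\tau|^2\le G,\qquad |A|^2\le2\kappa G .
\end{equation}
Let $h(z)=\int_0^z m(u)\,u\,(1+ku^2)^{-1/2}du$. The function $P=h(z)-f$ is smooth and positive on $\overline\Omega$. We define the \emph{radius} $R>0$ and the \emph{center} $c$ by
$$
h(\sn R)=P,\qquad c(x)=\exp_x(-\varrho\,\nu),\quad\text{where }\sn\varrho=z .
$$
Both are smooth, and $\varrho\le R$ with equality on $S$. So at a point $x\in S$ the sphere of center $c(x)$ and radius $R(x)$ is tangent to $S$, with the same outward normal. We write $\sigma=\sn R$ and $\mu=m(z)/m(\sigma)\in(0,1]$. From $\nabla(z^2/2)=yZ+z\tau$ we get
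\begin{equation}\label{grads}
\nabla y=kZ+\frac{kz}y\,\tau,\qquad\nabla P=\frac{mz}y\,\tau,\qquad\nabla R=\frac{\mu z}{y\sigma}\,\tau .
\end{equation}
The center is a smooth function of $(x,Z(x))$, and it is constant for the fields $\sn(d_q)\nabla d_q$, which solve $\nabla Z=yI$. Hence its differential is linear in $A$. As soon as $z\le C$ we thus have
\begin{equation}\label{dc}
|dc|+|\nabla R|\le C|A| .
\end{equation}
Differentiating $K$ we find
\begin{equation}\label{dK}
\nabla K=\Theta-VE,\qquad \Theta=k(X\otimes Z-Z\otimes X),\qquad E=A-\gamma\otimes\tau .
\end{equation}
Since $\Theta$ is skew-symmetric, the equation $\dv K=0$ reads
\begin{equation}\label{trace}
\tr A=b+\tr Q=\gamma\cdot\tau .
\end{equation}

\section{Proof of theorem \ref{key}}
We begin with two identities.

\begin{lemma}\label{identities}
Let $F=AX-(\tr A)X$. Then
$$
\dv F=0,\qquad \dv(VEZ)=V\tr(EA)+kZ\cdot F .
$$
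\end{lemma}

\begin{proof}
We have $F=\nabla_XZ-(\dv Z)X+(n-1)yX$, so by \eqref{boch}
$$
\dv F=-(n-1)(V\dv Z+kX\cdot Z)+(n-1)\dv(yX)=(n-1)\dv K=0 .
$$
By \eqref{boch}, \eqref{dK} and $\dv K=0$,
$$
\dv(\nabla_ZK)=-V\tr(EA)+k(Z\cdot AX-X\cdot AZ)-k(n-1)K\cdot Z .
$$
Moreover $\Theta Z=k(z^2X-(X\cdot Z)Z)$, whence
$$
\dv(\Theta Z)=k\big(2Z\cdot AX-X\cdot AZ-(\tr A)X\cdot Z\big)-k(n-1)K\cdot Z .
$$
Since $VEZ=\Theta Z-\nabla_ZK$, the second identity follows by subtraction.
\end{proof}

Consider the smooth vector field
$$
\mathcal C=\frac{VEZ+(\cs R-y)F}{\sigma}.
$$
On $S$ we have $\cs R=y$ and $Z=\sigma N$, so that
\begin{equation}\label{flux}
\mathcal C\cdot N=-N\cdot\nabla_NK=\dv_SK .
\end{equation}
By lemma \ref{identities} and \eqref{grads},
$$
\sigma\dv\mathcal C=V\tr(EA)-\alpha V\tau\cdot E\nu-\beta\,\frac zy\,\tau\cdot F,
$$
where
$$
\alpha=\frac{\mu z^2\cs R}{y\sigma^2},\qquad\beta=k(1-\mu)+\frac{\mu(\cs R-y)\cs R}{\sigma^2}.
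$$
If $k=0$ then $\beta=0$. If $k=1$ then $(z/y)F=V(A\gamma-(\gamma\cdot\tau)\gamma)$ by \eqref{trace}. In both cases
\begin{equation}\label{divC}
\sigma\dv\mathcal C=V\mathcal Q_{\alpha,\beta},\qquad
\mathcal Q_{\alpha,\beta}=\tr(EA)-\alpha\,\tau\cdot E\nu-\beta\big(\tau\cdot A\gamma-(\gamma\cdot\tau)^2\big).
\end{equation}
We have $\alpha,\beta\ge0$ and $\alpha+\beta\le1$. For $k=0$ this follows from $z\le\sigma$, and for $k=1$ from $y\le\cs R$ and
$$
\frac{z^2\cs R}y+(\cs R-y)\cs R=\cs^2R-\frac{\cs R}y\le\sigma^2 .
$$
The next lemma is the heart of the argument. Its constant does not depend on $\kappa$.

\begin{lemma}\label{positive}
If $\alpha,\beta\ge0$ and $\alpha+\beta\le1$, then $\mathcal Q_{\alpha,\beta}\ge G/C$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_1\nu+\gamma'$ with $\gamma'\perp\nu$, and let $\pi=\gamma\cdot\tau$. Then $\tr(EA)=\tr A^2-\tau\cdot A\gamma$ and
\begin{gather*}
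\tr A^2=b^2+2\kappa|t|^2+|Q|^2,\qquad\tau\cdot A\gamma=b\pi+\gamma_1\kappa|t|^2+t\cdot Q\gamma',\\
\tau\cdot E\nu=b^2+\kappa|t|^2-b\pi .
\end{gather*}
As $\mathcal Q_{\alpha,\beta}$ is affine in $(\alpha,\beta)$, it suffices to consider the vertices of the triangle:
\begin{align*}
\mathcal Q_{1,0}&=|Q|^2+(1-\gamma_1)\kappa|t|^2-t\cdot Q\gamma',\\
\mathcal Q_{0,1}&=|Q|^2+2(1-\gamma_1)\kappa|t|^2-2\,t\cdot Q\gamma'+(b-\pi)^2,\\
\mathcal Q_{0,0}&=\mathcal Q_{1,0}+b^2+\kappa|t|^2-b\pi .
\end{align*}
We have $\mathcal Q_{0,0}\ge\mathcal Q_{1,0}$ because $|b\pi|\le|\tau|^2$. Let $\varepsilon=1-|\gamma|^2\ge1-\gamma_0^2$. Then $2(1-\gamma_1)\ge1-\gamma_1^2=|\gamma'|^2+\varepsilon$. Hence both $2\mathcal Q_{1,0}$ and $\mathcal Q_{0,1}$ are at least
$$
|Q|^2-2|\gamma'|\,|Q|\,\sqrt\kappa|t|+(|\gamma'|^2+\varepsilon)\kappa|t|^2 .
$$
This quadratic form in $(|Q|,\sqrt\kappa|t|)$ has determinant $\varepsilon$ and trace at most $2$, so it is at least $\frac\varepsilon2(|Q|^2+\kappa|t|^2)$. Finally, \eqref{trace} gives $(1-\gamma_1)b=\gamma'\cdot t-\tr Q$, which controls $b^2$.
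\end{proof}

\begin{lemma}\label{maxp}
We have $z\le\sigma\le z_0+2$ on $\overline\Omega$.
\end{lemma}

\begin{proof}
By lemmas \ref{identities} and \ref{positive}, $\dv(VEZ)-kZ\cdot F=V\mathcal Q_{0,0}\ge0$. By \eqref{grads} and \eqref{trace},
$$
EZ=\frac ym\big(\kappa I-(\kappa-1)\nu\otimes\nu-\gamma\otimes\nu\big)\nabla P,\qquad
Z\cdot F=\frac ym\Big(X-\frac{k\,X\cdot Z}{yV}X\Big)\cdot\nabla P .
$$
The matrix in the first formula is smooth, since $\kappa=1$ for small $z$ and $\gamma\otimes\nu=kX\otimes Z/(yV)$. Its symmetric part is at least $(1-\gamma_0)I$. So $P$ is a subsolution of a linear elliptic equation without zeroth order term, and it attains its maximum on $S$. We conclude by lemma \ref{barrier}.
\end{proof}

\begin{proof}[Proof of theorem \ref{key}]
The bound on $Z$ is lemma \ref{maxp}. Integrating \eqref{divC} and using \eqref{flux} and lemma \ref{positive}, we obtain
\begin{equation}\label{gain}
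\mathcal G:=\int_\Omega\frac G\sigma\le C\int_SH\,K\cdot N .
\end{equation}
Since $\sigma\le C$, \eqref{AG} and H\"older's inequality give, for $1\le p\le2$,
$$
\|A\|_{L^p(\Omega)}^2\le C\,\|\kappa\|_{L^{p/(2-p)}(\Omega)}\,\mathcal G .
$$
By \eqref{kappa} and lemma \ref{barrier}, every finite power of $\kappa$ has bounded integral, and $\kappa\le C\log^2(2+1/\rho)$. Therefore
\begin{equation}\label{Ap}
\|A\|_{L^p(\Omega)}\le C\Lambda\sqrt{\mathcal G},\qquad
\Lambda=\begin{cases}1&\text{if }p<2,\\ \log(2+1/\rho)&\text{if }p=2.\end{cases}
\end{equation}
Together with \eqref{gain}, this proves the theorem.
\end{proof}

\section{Local quantitative estimates}\label{local}
In this section and in the next one $1\le p\le2$, and we set
$$
\delta=\delta_p(\Omega),\qquad\eta=\delta+\Lambda^2\delta^2 .
$$
We assume that $\eta\le\eta_0$, where $\eta_0=\eta_0(n,p,r,D)$ is small. In particular $|S|\le C$, by \eqref{area}.

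We have $\int_SK\cdot N=0$, $|K|\le C$ and $|\nabla K|\le C(1+|A|)$. So \eqref{gain} and \eqref{Ap} give $\mathcal G\le C\delta(1+\Lambda\sqrt{\mathcal G})$. Recalling that $\kappa=1$ where $R\le2r$, we deduce
\begin{equation}\label{small}
\int_\Omega G+\int_\Omega\frac G\sigma+\int_{\{R\le2r\}}|A|^2\le C\eta .
\end{equation}
By \eqref{Ap} and $\Lambda\delta\le\sqrt\eta$, it follows that
\begin{equation}\label{test}
\Big|\int_S(H-\lambda)\,Y\cdot N\Big|\le C\eta\qquad\text{whenever }|Y|\le1\text{ and }|\nabla Y|\le1+|A| .
\end{equation}

\subsection{Quantitative estimates for the radius}

\begin{lemma}\label{radius}
We have $\int_\Omega(R-r)^2+\int_S(R-r)^2\le C\eta$.
\end{lemma}

\begin{proof}
On $S$ we have $\sigma H=\dv_SZ=(n-1)\cs R+\tr Q$, that is,
$$
(H-\lambda)\,Z\cdot N=-(n-1)\frac{\sn(R-r)}{\sn r}+\tr Q .
$$
Applying \eqref{test} to a multiple of $(R-r)Z$, we get
\begin{equation}\label{r1}
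\int_S(R-r)^2\le C\eta+C\Big|\int_S(R-r)\tr Q\Big| .
\end{equation}
Let $U=(\tr A)Z-AZ=z\big((\tr Q)\nu-\kappa t\big)$, so that $U\cdot N=\sigma\tr Q$ on $S$. Since $U=(\dv Z)Z-\nabla_ZZ-(n-1)yZ$, formula \eqref{boch} gives
$$
\dv U=(\tr A)^2-\tr A^2+(n-1)\Big(y\tr A-\frac{kz^2}y\,b\Big).
$$
By \eqref{trace} and $|\gamma|\le z$ we obtain $|\dv U|\le C(G+\sigma\sqrt G)$. By \eqref{grads},
$$
|\nabla R\cdot U|\le\sigma\big|b\tr Q-\kappa|t|^2\big|\le C\sigma G .
$$
Hence $|\dv((R-r)U/\sigma)|\le C(G/\sigma+|R-r|\sqrt G)$. The divergence theorem, \eqref{small} and \eqref{r1} now yield
$$
\int_S(R-r)^2\le C\eta+C\sqrt\eta\,\|R-r\|_{L^2(\Omega)} .
$$
On the other hand $\dv((R-r)^2Z)\ge n(R-r)^2-C|R-r|\sqrt G$, so that
$$
\|R-r\|_{L^2(\Omega)}^2\le C\int_S(R-r)^2+C\sqrt\eta\,\|R-r\|_{L^2(\Omega)} .
$$
The two inequalities imply the claim.
\end{proof}

\subsection{Quantitative estimates for the center}
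For $q\in M$ and $x\in\overline\Omega$ we set
$$
\dd_q(x)=d(c(x),q)+|R(x)-r|,\qquad \B'_q=\B_{r/2}(q).
$$
No uniform Poincar\'e or trace inequality is available in $\Omega$. The next lemma provides a substitute for functions of the center and the radius.

\begin{lemma}\label{poincare}
Let $\Psi$ be a $1$-Lipschitz function on $M\times\mathbb R$ such that $\Psi(c,R)=0$ for $d(c,q)+|R-r|\ge r/4$. Let $u=\Psi(c,R)$ in $\overline\Omega$ and $u=0$ elsewhere, and let $\bar u$ be the mean of $u$ on $\B'_q$. Then
\begin{equation}\label{p1}
\int_{\B'_q}(u-\bar u)^2\le C\eta
\end{equation}
and
\begin{equation}\label{p2}
\int_\Omega u^2+\int_Su^2\le C\eta+C\int_{\B'_q}u^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dc} and \eqref{small}, $\int_\Omega|\nabla u|^2\le C\eta$. If $x\in S\cap\B'_q$, then $R(x)=d(x,c(x))\le r/2+d(c(x),q)$, so that $\dd_q(x)\ge r/2$. Hence $u$ vanishes near $S\cap\B'_q$, and \eqref{p1} is the Poincar\'e inequality in the ball $\B'_q$.

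Let $W=-e^{-\omega z^2}Z$ with $\omega=n/\sn^2(r/4)$. Then
$$
\dv W\ge e^{-\omega z^2}y\,(2\omega z^2-n)-C|A|\ge C^{-1}-C\one_{\{\varrho\le r/4\}}-C|A|,
$$
and $W\cdot N\le-1/C$ at the points of $S$ where $u\ne0$. Integrating $\dv(u^2W)$ and using $|u|\le C$, we get
$$
\int_\Omega u^2+\int_Su^2\le C\int_{\{\varrho\le r/4\}}u^2+C\int_{\{R\le2r\}}|u|\,|A| .
$$
A point where $u\neq0$ and $\varrho\le r/4$ lies in $\B'_q$. So \eqref{p2} follows from Young's inequality and \eqref{small}.
\end{proof}

\begin{proposition}\label{decomposition}
There are an integer $0\le J\le C$, points $c_1,\dots,c_J$ and smooth functions $\chi_i\colon\overline\Omega\to[0,1]$ with disjoint supports, such that $|\nabla\chi_i|\le C|A|$, $\dd_{c_i}\le r/5$ on the support of $\chi_i$, and
\begin{gather}
\int_\Omega\Big(1-\sum_i\chi_i\Big)+\int_S\Big(1-\sum_i\chi_i\Big)\le C\eta,\label{d1}\\
|\{0<\chi_i<1\}|+\big|\B_{2r/5}(c_i)\setminus\{\chi_i=1\}\big|+\int_\Omega|\nabla\chi_i|(1+|A|)\le C\eta,\label{d2}\\
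\int_S\chi_i\,\dd_{c_i}^2\le C\eta .\label{d3}
\end{gather}
\end{proposition}

\begin{proof}
We call a subset of $\overline\Omega$ \emph{small} if its volume and the area of its intersection with $S$ are at most $C\eta$. Let $\varepsilon=r/100$. Since $d(c,o)\le C$, there is a set $\mathcal N$ of at most $C$ points such that every value of $c$ is at distance less than $\varepsilon/4$ from $\mathcal N$. We say that $q\in\mathcal N$ is \emph{occupied} if $\{\dd_q<\varepsilon\}$ covers more than half of $\B'_q$. Note that if the function $u$ of lemma \ref{poincare} equals a constant on half of $\B'_q$, then \eqref{p1} holds with this constant in place of $\bar u$.

If $q$ is not occupied, then $u=(\varepsilon-\dd_q)_+$ vanishes on half of $\B_q'$, and \eqref{p1}, \eqref{p2} show that $\{\dd_q<\varepsilon/2\}$ is small. If $q$ is occupied, then $u=\min\{\varepsilon,(2\varepsilon-\dd_q)_+\}$ equals $\varepsilon$ on half of $\B'_q$, and \eqref{p1} gives
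\begin{equation}\label{occ}
\big|\B'_q\setminus\{\dd_q<2\varepsilon\}\big|\le C\eta .
\end{equation}
Let $q,q'$ be occupied with $d(q,q')\le r/2$. Then $\B'_q\cap\B'_{q'}$ contains a ball of radius $r/4$. By \eqref{occ} it contains a point where $\dd_q$ and $\dd_{q'}$ are both less than $2\varepsilon$, so that $d(q,q')<4\varepsilon$.

Let $q_1,\dots,q_J$ be a maximal family of occupied points at mutual distances greater than $r/2$. Every occupied point is within $4\varepsilon$ of some $q_i$. The set $\{|R-r|\ge\varepsilon/4\}$ is small by lemma \ref{radius}, and every point outside it satisfies $\dd_q<\varepsilon/2$ for some $q\in\mathcal N$. Consequently
$$
\mathcal E=\{\dd_{q_i}\ge5\varepsilon\text{ for all }i\}
$$
is small. Let $\chi_i$ be a smooth function of $(c,R)$, with values in $[0,1]$ and Lipschitz constant $C$, which equals $1$ for $\dd_{q_i}\le5\varepsilon$ and vanishes for $\dd_{q_i}\ge10\varepsilon$. The supports are disjoint and \eqref{d1} holds. Moreover $\{0<\chi_i<1\}\subset\mathcal E\cap\{R\le2r\}$, so that
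$$
|\{0<\chi_i<1\}|+\int_\Omega|\nabla\chi_i|(1+|A|)\le C\int_{\mathcal E\cap\{R\le2r\}}(1+|A|^2)\le C\eta .
$$

It remains to choose $c_i$. Let $\vartheta=\min\{1,(2-\dd_{q_i}/(10\varepsilon))_+\}$. We apply \eqref{p1} to the components of $u=\vartheta\exp_{q_i}^{-1}(c)$ and we set $c_i=\exp_{q_i}\bar u$. By \eqref{occ} we have $d(c_i,q_i)\le3\varepsilon$. This gives the bound on $\dd_{c_i}$ and, by \eqref{occ} again, the remaining part of \eqref{d2}. On $\{\dd_{q_i}<2\varepsilon\}$ we have $d(c,c_i)\le C|u-\bar u|$. Hence the square of $\vartheta\,d(c,c_i)$ has integral at most $C\eta$ over $\B'_{q_i}$. Now \eqref{p2} and lemma \ref{radius} give \eqref{d3}.
\end{proof}

\section{Proof of theorem \ref{main}}\label{proofmain}
We fix $i$ and write $\chi=\chi_i$. Let $\varphi$ be the extension of $\chi$ by zero outside $\overline\Omega$. Let $q$ be a point with $d(q,c_i)\le C\sqrt\eta$, let $\B=\B_r(q)$, and let $(s,\omega)\in(0,\infty)\times\mathbb S^{n-1}$ be polar coordinates at $q$. On the support of $\chi$ in $S$ we have $|s-r|\le r/4$ and
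$$
\mathsf e:=(s-r)^2+|N-\partial_s|^2\le C\,\dd_q^2,
$$
because $N(x)=\nabla d_{c(x)}(x)$ and $d(x,c(x))=R(x)$. So \eqref{d2} and \eqref{d3} give
\begin{equation}\label{excess}
\int_S\chi\,\mathsf e+\int_{\B_{r/3}(q)}(1-\varphi)+\int_M\varphi(1-\varphi)\le C\eta .
\end{equation}
The point of what follows is that every error term is quadratic, and therefore of order $\eta$. Norms of vector fields are taken on a ball of radius $C$ containing $\Omega\cup\B$.

\begin{lemma}\label{localized}
For every Lipschitz vector field $Y$,
\begin{equation}\label{l1}
\int_S\chi\,Y\cdot N=\int_M\varphi\dv Y+O(\eta\|Y\|_{L^\infty}).
\end{equation}
For every smooth vector field $Y$,
\begin{equation}\label{l2}
\int_S\chi\,(\dv_SY-\lambda\,Y\cdot N)=O(\eta\|Y\|_{C^1}).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{l1} follows from the divergence theorem and \eqref{d2}. For \eqref{l2} assume $\|Y\|_{C^1}\le1$. Applying \eqref{test} to a multiple of $\chi Y$, we see that it suffices to prove $\int_S\nabla^S\chi\cdot Y=O(\eta)$. The field $W=Z/\sigma$ equals $N$ on $S$, so $\nabla^S\chi\cdot Y$ is the normal component of $(\nabla\chi\cdot Y)W-(\nabla\chi\cdot W)Y$. Hence
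$$
\int_S\nabla^S\chi\cdot Y=\int_\Omega\nabla\chi\cdot\big((\dv W)Y-(\dv Y)W+[W,Y]\big).
$$
On the support of $\chi$ we have $|W|\le1$ and $|\nabla W|\le C(1+|A|)$. We conclude by \eqref{d2}.
\end{proof}

The hypersurface need not be a graph over $\partial\B$. The role of the graph function is played by
$$
w(\omega)=\int_0^\infty(\varphi-\one_\B)(s,\omega)\,\sn^{n-1}s\,ds .
$$
A radial rearrangement, and the normalization of the pole that we use below, also appear in \cite{FZ}.

\begin{lemma}\label{linear}
For every smooth function $\psi$ on $\mathbb S^{n-1}$ we have
\begin{gather}
\int_{\mathbb S^{n-1}}w\,\psi=\int_S\chi\,(s-r)\,\psi+O(\eta\|\psi\|_{L^\infty}),\label{w1}\\
\int_{\mathbb S^{n-1}}w\,\big(\Delta_\omega\psi+(n-1)\psi\big)=O(\eta\|\psi\|_{C^1}).\label{w2}
\end{gather}
Moreover
\begin{equation}\label{w3}
\int_M|\varphi-\one_\B|\le\int_{\mathbb S^{n-1}}|w|+C\eta .
\end{equation}
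\end{lemma}

\begin{proof}
We extend $\psi$ to be constant along rays. Let $\zeta(s)$ be a smooth function which vanishes for $s\le r/4$ and equals $1$ for $s\ge r/3$. The field
$$
Y=\zeta\,\psi\,\Big(\sn^{1-n}s\int_r^s\sn^{n-1}u\,du\Big)\partial_s
$$
vanishes on $\partial\B$. Its divergence is bounded by $C\|\psi\|_{L^\infty}$ and equals $\psi$ for $s\ge r/3$. By \eqref{excess},
$$
\int_M\varphi\dv Y=\int_M(\varphi-\one_\B)\dv Y=\int_{\mathbb S^{n-1}} w\,\psi+O(\eta\|\psi\|_{L^\infty}).
$$
On the support of $\chi$ in $S$ we have $Y\cdot N=(s-r)\psi+O(\mathsf e\|\psi\|_{L^\infty})$. So \eqref{l1} gives \eqref{w1}.

Next take $Y=\zeta\psi\,\partial_s$. On the support of $\chi$ in $S$,
$$
\dv_SY=\psi\,\frac{\cs s}{\sn s}\big(n-2+(N\cdot\partial_s)^2\big)-(N\cdot\partial_s)(N\cdot\nabla\psi).
$$
We have $1-N\cdot\partial_s\le\mathsf e$, $N\cdot\nabla\psi=(N-\partial_s)\cdot\nabla\psi$ and $(\cs/\sn)'=-1/\sn^2$. Therefore
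$$
\dv_SY-\lambda Y\cdot N=-\frac{(n-1)(s-r)\psi+\sn^2s\,\nabla\psi\cdot N}{\sn^2r}+O(\mathsf e\|\psi\|_{C^1}).
$$
The field $\sn^2s\,\nabla\psi$ is Lipschitz, is bounded by $C\|\psi\|_{C^1}$ and has divergence $\Delta_\omega\psi$, whose integral over $\B$ vanishes. By \eqref{l1},
$$
\int_S\chi\sn^2s\,\nabla\psi\cdot N=\int_{\mathbb S^{n-1}}w\,\Delta_\omega\psi+O(\eta\|\psi\|_{C^1}).
$$
Now \eqref{w2} follows from \eqref{l2} and \eqref{w1}.

To prove \eqref{w3}, note that almost every ray from $q$ meets $S$ transversally. Let $v(\omega)$ be the increasing variation of $s\mapsto\varphi(s,\omega)$ on $[r/3,\infty)$. Upward jumps occur only at points of $S$ where $N\cdot\partial_s<0$, and there $\mathsf e\ge2$. By the area formula, \eqref{d2} and \eqref{excess},
$$
\int_{\mathbb S^{n-1}}v\le C\int_\Omega|\nabla\chi|+C\int_S\chi\,\mathsf e\le C\eta .
$$
Put $w_-=\int_0^r(1-\varphi)\sn^{n-1}s\,ds$ and $w_+=\int_r^\infty\varphi\sn^{n-1}s\,ds$. Then
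$$
w_++w_-=|w|+2\min\{w_+,w_-\}.
$$
If $v(\omega)<1/3$, then on the corresponding ray either $\varphi\ge1/3$ on $(r/3,r)$, or $\varphi\le2/3$ on $(r,\infty)$. Since $w_-\le C$, in all cases
$$
\min\{w_+,w_-\}\le Cv+3\int_0^\infty\varphi(1-\varphi)\sn^{n-1}s\,ds+\int_0^{r/3}(1-\varphi)\sn^{n-1}s\,ds .
$$
We integrate in $\omega$ and use \eqref{excess}.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
If $\eta>\eta_0$ we take $J=0$, and the statement follows from \eqref{area}. So let $\eta\le\eta_0$. It suffices to bound the left hand side of \eqref{estimate} by $C\eta$.

We first choose the pole. With $q=c_i$, \eqref{w1}, \eqref{excess} and \eqref{w3} give $\|\varphi-\one_{\B_r(c_i)}\|_{L^1}\le C\sqrt\eta$. Hence the difference of the functions
$$
\Phi(q)=\int_M\varphi\,d_q,\qquad\Phi_0(q)=\int_{\B_r(c_i)}d_q
$$
is $C\sqrt\eta$-Lipschitz. The function $\Phi_0$ is convex, is radial about $c_i$ and has positive definite Hessian there. So
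$$
\Phi_0(q)-\Phi_0(c_i)\ge C^{-1}\min\{d(q,c_i)^2,\,d(q,c_i)\}.
$$
It follows that $\Phi$ has a minimum point $q$ with $d(q,c_i)\le C\sqrt\eta$, and we use it as the pole. The equation $\nabla\Phi(q)=0$ reads $\int_M\varphi\,\omega=0$. Thus $w$ is orthogonal to the spherical harmonics of degree one, which form the kernel of $\Delta_\omega+n-1$.

Let $\theta$ be a smooth function on $\mathbb S^{n-1}$ with $|\theta|\le1$, and let $\theta_1$ be its projection onto this kernel. By elliptic regularity, the equation $\Delta_\omega\psi+(n-1)\psi=\theta-\theta_1$ has a solution with $\|\psi\|_{C^1}\le C$. Then \eqref{w2} gives $\int w\,\theta=O(\eta)$. So $\|w\|_{L^1}\le C\eta$ and, by \eqref{w3},
\begin{equation}\label{f1}
\int_M|\varphi-\one_\B|\le C\eta .
\end{equation}
Finally, by \eqref{excess}, by \eqref{l1} with $Y=\zeta\partial_s$ and by \eqref{f1},
\begin{equation}\label{f2}
\int_S\chi=\int_S\chi\,\partial_s\cdot N+O(\eta)=\int_\B\dv(\zeta\partial_s)+O(\eta)=|\partial\B_r|+O(\eta).
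\end{equation}
We rename $q$ as $c_i$, sum \eqref{f1} and \eqref{f2} over $i$, and use \eqref{d1}.
\end{proof}

\begin{proof}[Proof of corollary \ref{stress}]
Let $p<2$ be the exponent conjugate to $q$. By the divergence theorem,
$$
\Big|\int_STN\cdot K\Big|\le\|\dv T\|_{L^1(\Omega)}\|K\|_{L^\infty(\Omega)}+\|T\|_{L^q(\Omega)}\|\nabla K\|_{L^p(\Omega)} .
$$
So $\delta_p(\Omega)$ is at most the sum of the three norms in the statement, and theorem \ref{main} applies.
\end{proof}

\section{Proof of theorem \ref{counter}}\label{proofcounter}
We may assume $2<p<\infty$. We fix a geodesic, called the axis, and we consider sets invariant under the group $O(n-1)$ of isometries which fix it pointwise. Such a set is described by its profile in a half-plane. By averaging, in the definition of $\delta_p$ it suffices to use equivariant fields.

We call an equivariant field on an invariant open set \emph{admissible} if $\|K\|_{L^\infty}+\|\nabla K\|_{L^p}\le1$. Away from the axis, an admissible field is bounded in $W^{1,p}$ of the two-dimensional profile. Since $p>2$, Morrey's inequality shows that admissible fields on uniformly Lipschitz profiles are equicontinuous away from the axis.

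The next lemma says that a hypersurface with surface tension $2$ can be hidden inside a domain.

\begin{lemma}\label{cracks}
Let $U'\Subset U$ be bounded invariant smooth open sets, with $U$ connected, and let $\Gamma=\partial U'$. Set
$$
\mathfrak m(K)=\int_{\partial U}(H-\lambda)\,K\cdot N+2\int_\Gamma H\,K\cdot N,
$$
and let $\|\mathfrak m\|$ be the supremum of $\mathfrak m$ over the admissible fields in $W^{1,p}(U)$. For every $\varepsilon>0$ there is a connected smooth open set $\Omega\subset U$ with $|U\setminus\Omega|<\varepsilon$ and $\delta_p(\Omega)<\|\mathfrak m\|+\varepsilon$.
\end{lemma}

\begin{proof}
Given $l>0$, choose a finite set $\mathcal Z_l$ in the profile of $\Gamma$, disjoint from the axis and $l$-dense in each component. For small $a>0$, delete from the profile of $\Gamma$ the points within distance $2a$ of $\mathcal Z_l$. Thicken the remaining arcs to closed strips of width $2a$, with smooth rounded tips of size $a$ modelled on a fixed shape. Let $\Omega_{l,a}$ be obtained from $U$ by removing the corresponding invariant set. It is smooth and connected, since the two sides of $\Gamma$ are joined by a bridge at each point of $\mathcal Z_l$. Moreover $|U\setminus\Omega_{l,a}|\to0$ as $a\to0$.

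Fix $l$ and let $K_a$ be admissible on $\Omega_{l,a}$, with $a\to0$. The sets $\{x\in U:d(x,\Gamma)>a\}$ are uniformly smooth. So a subsequence of $K_a$ converges, uniformly away from the axis, to fields $K^-$ on $U'$ and $K^+$ on $U\setminus\overline{U'}$. Together they form an admissible field on $U\setminus\Gamma$.

Near a point of $\mathcal Z_l$ we apply Morrey's inequality to the profile dilated by $1/a$. It shows that the oscillation of $K_a$ over the bridge and the two adjacent tips is $O(a^{1-2/p})$. This has two consequences. First, $K^+=K^-$ on $\mathcal Z_l$. Second, the tips do not contribute to the limit of the first variation. Indeed, along the profile of a tip the integral of $|H|$ is bounded, and the integral of $HN$ tends to $\pm2$ times the unit tangent of the profile of $\Gamma$, with opposite signs for the two tips.

Near the axis, $H$ and $K_a$ are bounded. Hence $\int_{\partial\Omega_{l,a}}(H-\lambda)K_a\cdot N$ converges to
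\begin{equation}\label{limit}
\int_{\partial U}(H-\lambda)\,K^+\cdot N+\int_\Gamma\big((H-\lambda)K^-+(H+\lambda)K^+\big)\cdot N,
\end{equation}
where $\Gamma$ is oriented as the boundary of $U'$.

Now let $l\to0$. Any sequence of such pairs $K^\pm$ has a subsequence which converges uniformly away from the axis. The two limits agree on $\Gamma$, so they define an admissible field $K\in W^{1,p}(U)$, and \eqref{limit} converges to $\mathfrak m(K)$. We have shown that
$$
\limsup_{l\to0}\,\limsup_{a\to0}\,\delta_p(\Omega_{l,a})\le\|\mathfrak m\|,
$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{counter}]
By the assumption on $r$, there is $r'>r$ such that spheres of radius $r'$ have mean curvature $\lambda/3$. Let $\Pi$ be a totally geodesic hyperplane orthogonal to the axis, and let $q_\pm$ be the points of the axis at distance $e\in(0,r')$ from $\Pi$. We set
$$
U_0=\B_{r'}(q_+)\cup\B_{r'}(q_-),\qquad\Sigma=U_0\cap\Pi .
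$$
Along $\partial\Sigma$, let $\nu_\pm$ be the outward conormals of the two caps which form $\partial U_0$, and let $\nu_0$ be the outward conormal of $\Sigma$. By symmetry $\nu_++\nu_-=-\theta\nu_0$, where $\theta$ goes continuously from $0$ to $2$ as $e$ goes from $0$ to $r'$. We choose $e$ so that $\theta=4/3$, that is, $3\nu_++3\nu_-+4\nu_0=0$. Then every $C^1$ field $K$ on $M$ satisfies
\begin{equation}\label{balance}
3\int_{\partial U_0}\dv_{\partial U_0}K+4\int_\Sigma\dv_\Sigma K=\lambda\int_{U_0}\dv K .
\end{equation}

For small $t>0$, let $U_t\supset U_0$ be obtained by rounding the corner of the profile at scale $t$. Let $U'_t\Subset U_0\setminus\Pi$ be obtained by moving the boundaries of the two components of $U_0\setminus\Pi$ inward by $t$ and rounding their corners at scale $t$. We do this so that the profiles are uniformly Lipschitz and have uniformly bounded total curvature. Let $\mathfrak m_t$ be the functional of lemma \ref{cracks} for the pair $U'_t\Subset U_t$. For a fixed $C^1$ field $K$,
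$$
\mathfrak m_t(K)=\int_{\partial U_t}\dv_{\partial U_t}K+2\int_{\partial U'_t}\dv_{\partial U'_t}K-\lambda\int_{U_t}\dv K .
$$
As $t\to0$, $\partial U'_t$ covers $\partial U_0$ once and $\Sigma$ twice, so $\mathfrak m_t(K)\to0$ by \eqref{balance}.

The $\mathfrak m_t$ are vector measures of uniformly bounded mass, hence they converge weakly to zero. Their mass near the axis is uniformly small, and admissible fields on $U_t$ are equicontinuous away from the axis. By the Arzel\`a--Ascoli theorem $\|\mathfrak m_t\|\to0$. Lemma \ref{cracks} now gives connected smooth sets $\Omega_j$, of bounded diameter, which converge in measure to $U_0$ and satisfy $\delta_p(\Omega_j)\to0$. Their boundary areas are bounded by \eqref{area}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} A. D. Alexandrov, A characteristic property of spheres, {\em Ann. Mat. Pura Appl.} 58 (1962), 303--315.
\bibitem{CM} G. Ciraolo, F. Maggi, On the shape of compact hypersurfaces with almost constant mean curvature, arXiv:1503.06674.
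\bibitem{CRV} G. Ciraolo, A. Roncoroni, L. Vezzoni, Quantitative stability for hypersurfaces with almost constant curvature in space forms, arXiv:1812.00775.
\bibitem{CV1} G. Ciraolo, L. Vezzoni, A sharp quantitative version of Alexandrov's theorem via the method of moving planes, arXiv:1501.07845.
\bibitem{CV2} G. Ciraolo, L. Vezzoni, Quantitative stability for hypersurfaces with almost constant mean curvature in the hyperbolic space, arXiv:1611.02095.
\bibitem{CF} F. Colasuonno, F. Ferrari, The Soap Bubble Theorem and a $p$-Laplacian overdetermined problem, arXiv:1903.00881.
\bibitem{DM} M. G. Delgadino, F. Maggi, Alexandrov's theorem revisited, arXiv:1711.07690.
\bibitem{DMMN} M. G. Delgadino, F. Maggi, C. Mihaila, R. Neumayer, Bubbling with $L^2$-almost constant mean curvature and an Alexandrov-type theorem for crystals, arXiv:1705.10117.
\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, Sharp stability of Alexandrov's theorem for $C^1$ domains in the small-excess regime, arXiv:2606.13335.
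\bibitem{GT} D. Gilbarg, N. S. Trudinger, {\em Elliptic partial differential equations of second order}, second edition, Springer, 1983.
\bibitem{GP} J. Gon\c calves da Silva, G. Poggesi, Optimal quantitative stability for the anisotropic Alexandrov soap bubble theorem and Heintze--Karcher inequality, arXiv:2610.39365.
\bibitem{JN} V. Julin, J. Niinikoski, Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow, arXiv:2005.13800.
\bibitem{KM} B. Krummel, F. Maggi, Isoperimetry with upper mean curvature bounds and sharp stability estimates, arXiv:1606.00490.
\bibitem{MP} R. Magnanini, G. Poggesi, On the stability for Alexandrov's Soap Bubble theorem, arXiv:1610.07036.
\bibitem{Po} G. Poggesi, Bubbling and quantitative stability for Alexandrov's Soap Bubble Theorem with $L^1$-type deviations, arXiv:2405.06376.
\bibitem{QX} G. Qiu, C. Xia, A generalization of Reilly's formula and its applications to a new Heintze--Karcher type inequality, arXiv:1405.4518.
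\bibitem{Re} R. C. Reilly, Applications of the Hessian operator in a Riemannian manifold, {\em Indiana Univ. Math. J.} 26 (1977), 459--472.
\bibitem{Sc} J. Scheuer, Stability from rigidity via umbilicity, arXiv:2103.07178.
\bibitem{SX} J. Scheuer, C. Xia, Stability for Serrin's problem and Alexandroff's theorem in warped product manifolds, arXiv:2207.02491.
\bibitem{Tor} Smooth Minkowski flows for torsional rigidity, preprint, arXiv:2612.39229.
\bibitem{We} H. F. Weinberger, Remark on the preceding paper of Serrin, {\em Arch. Rational Mech. Anal.} 43 (1971), 319--320.
\end{thebibliography}

\end{document}
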